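# Generic finiteness of stationary geodesic nets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Staffa's bumpy metrics theorem says that for a generic Riemannian metric all embedded stationary geodesic nets are nondegenerate. This does not prevent nets from accumulating. We prove that on a closed manifold of any dimension $n\ge2$, a generic metric has only finitely many stationary geodesic nets of length at most $L$, for every $L$. There is no restriction on their graphs or multiplicities. For fixed $L$ this holds on a $C^3$-open dense set of metrics. As part of the proof we show, in every dimension, that the number of vertices of a stationary geodesic net is bounded in terms of its length.

## 1. Introduction

Let $g$ be a $C^3$ Riemannian metric on a manifold of dimension $n\geq 2$. A **$g$-net** is a closed, locally finite, embedded graph with geodesic edges and positive integer weights, such that at each point the weighted sum of the outgoing unit tangents is zero. It may be disconnected and may have closed geodesics as components. Its **vertices** are the points of degree at least three. Length is counted with weights.

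We identify a net with its varifold, and convergence of nets means varifold convergence. Every stationary $\Gamma$-net in the sense of [St], embedded or not, defines a net. For smooth $g$, nets are exactly the stationary integral $1$-varifolds [AA].

For a closed manifold $M$, let $\mathcal M^k$ be the space of $C^k$ metrics. A net is **nondegenerate** if all its Jacobi fields are tangent to its edges. A metric is **bumpy** if all its nets are nondegenerate.

### Previous results

Staffa [St, Theorem 0.3], extending work of White [W], proved that bumpy metrics are Baire generic in $\mathcal M^k$ for $3\le k\le\infty$. Chodosh and Mantoulidis [CM] independently proved a version for surfaces.

Nondegeneracy isolates a net only among $C^2$-close nets with the same weighted graph. It gives countability of the set of nets. It does not give finiteness, because in a limit edges can merge or collapse. Staffa [St, Remark 0.4] explicitly leaves open whether, for a generic metric, figure eights can converge to a closed geodesic of multiplicity two. In place of finiteness, Chodosh and Mantoulidis showed in dimension two that generically the nets with bounded length and boundedly many vertices form a set of Lusternik–Schnirelmann category zero.

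A second obstacle is that nets of bounded length might have arbitrarily many vertices. Frolov, Gorodkov, Korshunov and Nabutovsky [FGKN] excluded this on surfaces. Bosch [Bo] excluded it for nets in $\mathbb R^n$ converging to a multiple of a line. The general case is stated as a conjecture ("Spencer's Bus Stop Problem") in [Bo, Conjecture 2].

### New results

**Theorem A.** *Let $M$ be a closed manifold of dimension $n\ge2$ and let $L>0$. There is an open set $\mathcal O_L\subset\mathcal M^3$, with $\mathcal O_L\cap\mathcal M^k$ dense in $\mathcal M^k$ for every $3\le k\le\infty$, such that each $g\in\mathcal O_L$ has the following properties.*

1. *There are only finitely many $g$-nets $V^1,\dots,V^N$ of length at most $L$, and they are nondegenerate.*
2. *For $g'$ in a $C^3$-neighbourhood of $g$ there are exactly $N$ such $g'$-nets. They depend continuously on $g'$ and have the same weighted graphs as $V^1,\dots,V^N$.*

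Intersecting over $L\in\mathbb N$ strengthens Staffa's theorem, in the same range of $k$, and settles the question about figure eights.

**Corollary.** *Let $3\le k\le\infty$. For a Baire generic $g\in\mathcal M^k$, all nets are nondegenerate, and for every $L$ only finitely many have length at most $L$. In particular, the lengths of nets form a closed discrete set, and every convergent sequence of nets is eventually constant.*

**Theorem B.** *For every $n\geq2$ and $\Lambda>0$ there are $\varepsilon>0$ and $N$ with the following property. Let $g$ be a metric on $B_2\subset\mathbb R^n$ that is $\varepsilon$-close in $C^3$ to the Euclidean metric. Then every $g$-net in $B_2$ of length at most $\Lambda$ has at most $N$ vertices in $B_1$.*

Cover by small coordinate balls and rescale. It follows that in any Riemannian manifold, for open sets $O\Subset O'$, the number of vertices in $O$ is bounded in terms of the length in $O'$. This is the conjecture in [Bo]. The bound is locally uniform in the metric for the $C^3$ topology.

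To my knowledge, Theorem A is new in every dimension, even for a fixed graph, and Theorem B is new for $n\ge3$. Unlike the bounds in [FGKN] and [Bo], the bound in Theorem B is not explicit.

### Method

Theorem B is proved by induction on the density, using a bubble and neck decomposition. A neck splits into bundles of nearly parallel strands, which behave like elastically colliding particles. Euclidean versions of Lemmas 3.1 and 3.3 are due to Bosch [Bo], and the slicing argument in Lemma 3.1 also appears there. The virial identity and the clustering of velocities in Lemma 3.3 are ideas from the theory of hard balls [V, I].

For Theorem A we write the length of nets near a given net $V$, up to a constant and a negligible error, as $f+\delta\,a(z)$. Here $f,\delta,z$ are semialgebraic and depend only on the angles of $V$. The function $\delta$ measures the squared deviation from $V$, and the smooth function $a$ carries the rest of the metric. A Sard-type lemma, in the spirit of [KOS], shows that generically there are no critical points with small $\delta>0$.

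## 2. Quoted results

**Staffa's theorems** [St, Theorems 0.2 and 0.3]. *Let $M$ be closed. Let $\Gamma$ be a connected weighted graph which is a circle or has all degrees at least three. Consider the pairs $(g,[f])$, where $g\in\mathcal M^3$ and $f:\Gamma\to M$ is an embedded $g$-stationary net, with the $C^2$ topology on edges modulo reparametrization. These pairs form a second countable $C^1$ Banach manifold. The differential of its projection to $\mathcal M^3$ is an isomorphism exactly at the nondegenerate pairs. Bumpy metrics are residual in $\mathcal M^\infty$.*

Apply the inverse function theorem to each connected component of a net. We obtain countably many **branches** $(U,V(\cdot))$. Here $U\subset\mathcal M^3$ is open, and $V(g)$ is a nondegenerate $g$-net with a fixed weighted graph, whose edges depend continuously on $g\in U$ in $C^2$. The branches have two properties.

* **(B1)** Every nondegenerate $g$-net is $V(g)$ for some branch with $g\in U$.
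* **(B2)** Suppose $g_j\to g\in U$, and $V_j$ are $g_j$-nets with the weighted graph of $V(g)$, whose edges converge in $C^2$ to those of $V(g)$. Then $V_j=V(g_j)$ for large $j$.

The sets $U$ may be taken subordinate to any given open cover of $\mathcal M^3$.

**Varifolds.** We use the monotonicity formula and the following two facts about $1$-varifolds in open subsets of $\mathbb R^n$.

* A stationary varifold with density at least $1$ on its support is rectifiable. At almost every point its blow-ups converge to a line, weighted by the density [A, Si].
* A stationary integral varifold is a net [AA].

**Semialgebraic sets.** We use the Tarski–Seidenberg theorem, semialgebraic choice, and decomposition into finitely many Nash (analytic and semialgebraic) cells [BCR].

## 3. The number of vertices

In this section $g_E$ is the Euclidean metric, and balls, angles and masses are Euclidean. For a net $V$ put
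$$\theta_V(x,r)=\frac{\|V\|(\bar B(x,r))}{2r}.$$
Let $\theta_V(x,0)\in\frac12\mathbb Z$ be the density, which is half the total weight of the half-edges at $x$.

An **approximating sequence** on an open set $\Omega\subset\mathbb R^n$ consists of metrics $g_j\to g_E$ in $C^3_{\rm loc}(\Omega)$ and $g_j$-nets $V_j$ converging to a varifold $V$. The limit is stationary. Write $\theta_j=\theta_{V_j}$. For balls contained in a fixed compact subset of $\Omega$, the monotonicity formula gives
$$\theta_j(x,r)\le(1+o(1))\,\theta_j(x,r'),\qquad 0\le r\le r', \tag{3.1}$$
uniformly as $j\to\infty$. Hence the densities of $V_j$ are locally bounded, the supports converge locally in the Hausdorff sense, and $V$ has density at least $1$ on its support. Magnifying about varying centres preserves the convergence $g_j\to g_E$.

We will use the following observation twice.

**(∗)** Suppose the total weight at a vertex is bounded, the metric is close enough to $g_E$, and all edges at the vertex make a small enough angle with a fixed line. Then the total weights on the two sides of the vertex are equal. Indeed, by balancing, their difference is an integer of absolute value less than $1$.

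Use orthonormal coordinates $(t,y)\in\mathbb R\times\mathbb R^{n-1}$. A **system of $Q$ strands** over a compact interval $I$ is a list of continuous maps $y_1,\dots,y_Q:I\to\mathbb R^{n-1}$ such that each graph consists of finitely many geodesic segments, and the sum of the graphs is a net over the interior of $I$. Its **slope** is $\max_i\sup|y_i'|$.

**Lemma 3.1.** *Suppose that in an open ball $B$ the limit of an approximating sequence is a line $\ell$ through the centre, with real weight $\Theta>0$.*

1. *The angles between $\ell$ and the edges of $V_j$ tend to zero, uniformly on compact subsets of $B$.*
2. *$\Theta$ is an integer. In a small cylinder about the centre, $V_j$ is for large $j$ a system of $\Theta$ strands of slope $o(1)$.*

*Proof.* Let $y$ be a linear function constant on $\ell$. Let $\chi\in C_c^\infty(B)$ be nonnegative, and let $\varphi:\mathbb R\to[0,1]$ be smooth and nondecreasing. Test stationarity with the field $\chi\,\varphi(y)\nabla^{g_j}y$. With $\tau$ the unit tangent and $ds$ the weighted $g_j$-length, we get
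$$\int_{V_j}\chi\,\varphi'(y)(\partial_\tau y)^2\,ds\le\int_{V_j}\big(|\partial_\tau\chi|\,|\partial_\tau y|+\chi\,|\mathrm{Hess}_{g_j}y|\big)\,ds=:\eta_j .$$
The number $\eta_j$ does not depend on $\varphi$, and it tends to zero by varifold convergence.

Let $x$ be an interior point of an edge with $\partial_\tau y(x)\ne0$, and let $\varphi'$ tend to the Dirac mass at $y(x)$. The contribution of this edge alone gives $\chi(x)|\partial_\tau y(x)|\le\eta_j$. This proves (1).

By Hausdorff convergence, $V_j$ avoids the lateral boundary of the cylinder. By (1) and (∗) it decomposes there into $Q_j$ strands. Convergence of mass gives $Q_j\to\Theta$. ∎

**Lemma 3.2.** *The limit $V$ of an approximating sequence is a net.*

*Proof.* The varifold $V$ is rectifiable. At almost every point its blow-up is a weighted line. This line is also the limit of a diagonal sequence of magnifications of the $V_j$, so its weight is an integer by Lemma 3.1. Thus $V$ is stationary and integral. ∎

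**Lemma 3.3.** *For each $n$ and $Q$ there are $\varepsilon_Q>0$ and $N_Q$ with the following property. Suppose a system of $Q$ strands has slope at most $\varepsilon_Q$, and lies in a ball of radius at most $1/2$ on which $\|g-g_E\|_{C^3}\le\varepsilon_Q$. Then it has at most $N_Q$ vertices.*

*Proof.* We use induction on $Q$, with $\varepsilon_Q$ decreasing and $N_Q$ increasing. A single strand is a geodesic. Let $Q\ge2$ and $\varepsilon=\varepsilon_Q$. The constants $c,C$ and those implicit in $O(\cdot)$ depend only on $n$ and $Q$. Note that $|I|\le1$.

Call $G\subset\{1,\dots,Q\}$ *isolated* over an interval if its strands do not meet the other strands there. Call a compact interval *split* if some nonempty proper subset is isolated over it. By induction there are at most $2N_{Q-1}+2Q$ vertices over a split interval.

*Step 1: internal energy.* The forward unit tangent covector of a strand is $p\cdot dy-H(t,y,p)\,dt$, where $H$ is the root near $-1$ of $|p\cdot dy-H\,dt|_g=1$. Between vertices, $(y_i,p_i)$ satisfies Hamilton's equations for $H$, and $|p_i|\le C\varepsilon$. For $g_E$ we have $H=-\sqrt{1-|p|^2}$. So on the region $|p|\le C\varepsilon$,
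$$\big\|H+1-\tfrac12|p|^2\big\|_{C^3}\le C\varepsilon. \tag{3.2}$$
Balancing says that at each vertex the sums of $p_i$ and of $H(t,y_i,p_i)$, over the strands through that vertex, are conserved. We take the $p_i$ right-continuous.

Put $\zeta_i=(y_i,p_i)$, and let $\bar\zeta_G=(\bar y_G,\bar p_G)$ be the mean over $G$. Define
$$u_G^2=\sum_{i\in G}|\zeta_i-\bar\zeta_G|^2,\qquad E_G=\sum_{i\in G}\big(H(t,\zeta_i)-H(t,\bar\zeta_G)\big).$$
Over an interval $J$ where $G$ is isolated, $\bar p_G$ and $E_G$ are continuous. With $X_H$ the Hamiltonian vector field, between vertices we have
$$E_G'=\sum_{i\in G}\big(H_t(t,\zeta_i)-H_t(t,\bar\zeta_G)\big)-\nabla_\zeta H(t,\bar\zeta_G)\cdot\sum_{i\in G}\big(X_H(t,\zeta_i)-X_H(t,\bar\zeta_G)\big).$$
Expand about $\bar\zeta_G$. The linear terms cancel in each sum, so (3.2) gives
$$E_G=\tfrac12\sum_{i\in G}|p_i-\bar p_G|^2+O(\varepsilon u_G^2),\qquad E_G'=O(\varepsilon u_G^2). \tag{3.3}$$
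Thus $E_G+\sum_{i\in G}|y_i-\bar y_G|^2$ is continuous, is comparable to $u_G^2$, and has derivative $O(u_G^2)$. By Gronwall's inequality,
$$u_G(t)\le C\,u_G(t')\qquad(t,t'\in J). \tag{3.4}$$

*Step 2: a virial estimate.* Take $G$ to be the set of all strands and drop it from the notation. Put $\xi=(y_i-\bar y)_i$, $\pi=(p_i-\bar p)_i$ and $\sigma=\sup_I u$. If $\sigma=0$ there are no vertices, so assume $\sigma>0$. By (3.4), $u\ge c\sigma$ on $I$. By (3.2) and (3.3), between vertices
$$\xi'=\pi+O(\varepsilon\sigma),\qquad \pi'=O(\varepsilon\sigma),\qquad |\pi|^2=\kappa+O(\varepsilon\sigma^2), \tag{3.5}$$
where $\kappa$ is constant on $I$. The function $\langle\xi,\pi\rangle$ is continuous, because strands that exchange momentum are at the same point.

Let $|\xi|$ attain its minimum $d$ at $t_0$. By symmetry it suffices to count the vertices with $s=t-t_0\ge0$. Put $c_0=\langle\xi,\pi\rangle(t_0)$. Integrating (3.5) and using $|\xi|\le d+C\sigma s$ gives
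$$\langle\xi,\pi\rangle=c_0+\kappa s+O(\varepsilon\sigma^2s),\qquad |\xi|^2=d^2+2c_0s+\kappa s^2+O\big(\varepsilon\sigma s(d+\sigma s)\big).$$
Therefore
$$|\xi-s\pi|^2\le2d^2+C\varepsilon\sigma^2s^2. \tag{3.6}$$

*Step 3: short times.* Let $K$ be a large constant, chosen below. Suppose $d>0$, and put $s_1=Kd/\sigma$. At each time $|\xi|\geq d$, so the points $y_i$ can be divided into two sets at distance at least $cd$. Relative speeds are $O(\sigma)$. Hence every interval of length at most $cd/\sigma$ is split, after decreasing $c$. So the number of vertices with $0\le s\le s_1$ is bounded in terms of $n,Q,K$.

If $d=0$, choose $s_1>0$ so small that no vertex has $0<s\le s_1$. At most $Q$ vertices have $s=0$.

*Step 4: long times.* We may assume $t_1=t_0+s_1<\max I$. We show that $[t_1,\max I]$ is split. By (3.6),
$$|\xi(t_1)-s_1\pi(t_1)|\le\eta\sigma s_1,\qquad \eta=C(K^{-1}+\sqrt\varepsilon). \tag{3.7}$$
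Since $u(t_1)\ge c\sigma$ and $s_1\le 1$, for small $\eta$ this forces $\max_{i,k}|p_i-p_k|(t_1)\ge c_1\sigma$, with $c_1=c_1(n,Q)>0$.

Let $A>2$. Among the numbers $c_1\sigma A^{-l}$, $1\le l\le Q^2$, choose $\mu$ so that no distance $|p_i-p_k|(t_1)$ lies in $(\mu,A\mu)$. Then $|p_i-p_k|(t_1)\le\mu$ defines an equivalence relation with at least two classes. Choose $K$ and $\varepsilon$, depending on $A$, so that $\eta$ and $\varepsilon$ are at most $c_1A^{-Q^2}$. Then $\eta\sigma\le\mu$ and $\varepsilon\sigma\le\mu$. By (3.7), each class $G$ has $u_G(t_1)\le C\mu$.

Until strands of different classes meet, each class is isolated. During that time, for $i\in G$, we have $p_i-\bar p_G=O(\mu)$ by (3.4). Also $\bar p_G-\bar p$ is continuous with derivative $O(\varepsilon\sigma)$. So $\xi_i'=\pi_i(t_1)+O(\mu)$. Together with (3.7) this gives
$$|\xi_i(t)-s\,\pi_i(t_1)|\le C_1\mu s$$
up to and including the first meeting time, with $C_1$ independent of $A$. Take $A=2C_1+3$. Strands of different classes then stay at distance at least $3\mu s>0$, so they never meet. ∎

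### Proof of Theorem B

Call $p$ a *concentration point* of an approximating sequence if the number of vertices of $V_j$ in every neighbourhood of $p$ is unbounded. If Theorem B fails, varifold compactness gives a sequence with a concentration point.

By Lemma 3.2, densities of limits lie in $\frac12\mathbb Z$. Among all approximating sequences and concentration points, choose one for which $\Theta=\theta_V(p,0)$ is minimal. Take $p=0$. Pass to a subsequence so that the number of vertices in every neighbourhood of $0$ tends to infinity.

The point $0$ lies in the support of $V$. By Lemmas 3.1 and 3.3 it is a vertex of $V$. Choose $R\le1/10$ so that in $B(0,5R)\Subset\Omega$ the net $V$ consists of at least three rays, with distinct directions $v_k$ and weights $m_k$. Then $\sum m_k=2\Theta$. Balancing and the strict triangle inequality give $m_k<\Theta$, so $m_k\le\Theta-\frac12$.

*Step 1: the smallest scale.* Define
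$$r_j=\inf\{r\in(0,R]:\ \theta_j(x,r)\ge\Theta-\tfrac14\text{ for some }|x|\le R\}.$$
Then $r_j\to0$. If $r_j>0$, the infimum is attained at some point $x_j$. If $r_j=0$ and $j$ is large, compactness and (3.1) give a point $x_j$ of density greater than $\Theta-\frac12$, hence at least $\Theta$.

In both cases $x_j\to0$, by (3.1) and $m_k\le\Theta-\frac12$. Translate so that $x_j=0$; this does not change the limit. After passing to a subsequence, we claim:

* **(a)** For each $K$, the number of vertices of $V_j$ in $\bar B(0,Kr_j)$ is bounded.
* **(b)** If $0<s_j\le3R$ and $r_j/s_j\to0$, then $\theta_j(0,s_j)\to\Theta$.

The upper bound in (b) holds for all radii $s_j\le 3R$, by (3.1). If $r_j=0$ for all $j$, the rest is immediate.

Otherwise we may assume that all $r_j>0$ and that $V_j/r_j$ converges to a net $W$ in $\mathbb R^n$. By the definition of $r_j$, all densities of $W$ are at most $\Theta-\frac14$. By minimality of $\Theta$, this sequence has no concentration points. This gives (a).

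Next, $\Theta-\frac14\le\theta_W(0,r)\le\Theta$ for $r\ge1$. A blow-down of $W$ is a cone, and is a net by Lemma 3.2. So $\lim_{r\to\infty}\theta_W(0,r)$ lies in $\frac12\mathbb Z$ and must equal $\Theta$. With (3.1) this gives (b).

*Step 2: the neck is almost radial.* Fix $\eta>0$, small in terms of $\Theta$ and the angles between the $v_k$. We claim there is $K$ such that, for large $j$, the edges of $V_j$ in
$$\mathcal A_j=\{Kr_j<|x|\le R\}$$
everywhere make an angle at most $\eta$ with the radial line.

If not, along a subsequence there are offending points $z_j$ with $r_j/|z_j|\to0$. By (b), a subsequential limit of $V_j/|z_j|$ has constant mass ratio about $0$ in $B_3$. It is therefore a cone, and it is a net. Near the limit of $z_j/|z_j|$ it is a weighted radial line. This contradicts Lemma 3.1(1).

*Step 3: the neck splits.* By (∗), $V_j$ is in $\mathcal A_j$ a sum of piecewise geodesic strands, each meeting every sphere about $0$ in $\mathcal A_j$ once. By Lemma 3.1, exactly $m_k$ of them end near $Rv_k$, with direction $v_k+o(1)$. Call these the $k$-th group.

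Follow the strands inward from radius $R$ until two groups first meet. Let $P_k(r)\in\mathbb R^n$ be the sum of the outward unit tangent covectors of the $k$-th group at radius $r$. Before the groups meet, $P_k$ is continuous by balancing. Its derivative is $o(1)$ by the geodesic equation. Hence $P_k(r)=m_kv_k+o(1)$, uniformly in $r$.

Now $P_k$ is a sum of $m_k$ vectors of length $1+o(1)$. So each of these vectors is $v_k+o(1)$. By Step 2, the $k$-th group lies within angle $2\eta$ of $v_k$, as seen from $0$. These closed cones are disjoint away from $0$. Therefore the groups never meet in $\mathcal A_j$.

In the coordinate $t=x\cdot v_k$, the $k$-th group is thus a system of $m_k$ strands of slope $o(1)$ over every compact subinterval of $(Kr_j,R/2]$. By Lemma 3.3, at most $\sum_kN_{m_k}$ vertices lie in $\{2Kr_j<|x|<R/2\}$. Together with (a), this contradicts concentration at $0$. ∎

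**Corollary 3.4.** *Let $M$ be closed, let $g_j\to g$ in $\mathcal M^3$, and let $V_j$ be nonempty $g_j$-nets of bounded length. Then their weights and their numbers of vertices and edges are bounded. A subsequence converges to a nonempty $g$-net, both as varifolds and in the Hausdorff sense.*

*Proof.* Theorem B bounds the number of vertices. Monotonicity bounds the degrees, the weights and the number of components. Cut $V_j$ into boundedly many short geodesic segments and pass to the limit. The result is a stationary finite sum of geodesic segments with integer weights, hence a net. The lower mass bound from monotonicity shows that it is nonempty and gives Hausdorff convergence. ∎

## 4. A Sard lemma for asymptotic critical points

Let $\mathcal B$ be a compact semialgebraic set, $Y$ a Nash manifold, and $X\subset\mathcal B\times Y$ a semialgebraic set with open fibres $X_\lambda$. Let
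$$f:Y\to\mathbb R,\qquad\delta:X\to(0,\infty),\qquad z:X\to\mathbb R^D$$
be semialgebraic, and smooth in the variable $q\in Y$. Differentials are taken in $q$.

Let $S_\lambda$ be the set of all $(z(\lambda,q),\alpha,\beta,\delta(\lambda,q))$, where $q\in X_\lambda$, $\alpha\in\mathbb R$ and $\beta\in\mathbb R^D$ satisfy
$$df+\alpha\,d\delta+\delta\,\beta\cdot dz=0\quad\text{at }q. \tag{4.1}$$
For $\alpha=a(z)$ and $\beta=\nabla a(z)$, this says that $q$ is a critical point of $f+\delta\,a(z)$. Define the semialgebraic set
$$\Lambda_\lambda=\{(z,\alpha,\beta):(z,\alpha,\beta,0)\in\overline{S_\lambda}\}.$$

**Lemma 4.1.**

1. *For $\lambda$ in a residual subset of $\mathcal B$ the following holds: if $\lambda_j\to\lambda$ and points of $S_{\lambda_j}$ converge to $(z,\alpha,\beta,0)$, then $(z,\alpha,\beta)\in\Lambda_\lambda$.*
2. *Fix any $\lambda$ and a smooth function $a(t,z)$ on an open subset of $\mathbb R\times\mathbb R^D$. For almost every $t$, there is no $z$ with*
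$$\big(z,a(t,z),\nabla_za(t,z)\big)\in\Lambda_\lambda\qquad\text{and}\qquad\partial_ta(t,z)\ne0. \tag{4.2}$$

*Proof.* (1) For a rational open ball $O$, the set $\mathcal B_O=\{\lambda:S_\lambda\cap O\ne\emptyset\}$ is semialgebraic. It is thus a finite Boolean combination of closed sets, so its boundary in $\mathcal B$ is nowhere dense. Take $\lambda$ outside all these boundaries. If $O$ contains $(z,\alpha,\beta,0)$, then $\lambda\in\overline{\mathcal B_O}$, and so $\lambda\in\mathcal B_O$. This proves (1).

(2) Decompose $\Lambda_\lambda$ into Nash cells. We first show that $\omega=d\alpha-\beta\cdot dz$ vanishes on each cell. Otherwise there is a Nash arc $\gamma(s)$ in $\Lambda_\lambda$ with $\omega(\gamma')$ nowhere zero.

By semialgebraic choice, there are solutions $(q,\alpha,\beta)(s,\epsilon)$ of (4.1), semialgebraic in $(s,\epsilon)$, with
$$0<\delta<\epsilon,\qquad|(z,\alpha,\beta)-\gamma(s)|<\epsilon.$$
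By cell decomposition they are analytic on some rectangle $I\times(0,\epsilon_0)$.

We use Puiseux's theorem with a parameter: after shrinking $I$ and substituting $\epsilon=u^N$, the functions $z,\alpha,\beta,\delta$ extend analytically in $(s,u)$ across $u=0$. To recall why, note that each coordinate satisfies a squarefree polynomial equation over $\mathbb R[s,\epsilon]$. For all but finitely many $s_0$, its leading coefficient and discriminant are powers of $\epsilon$ times polynomials that do not vanish at $(s_0,0)$. Near such a point the roots become single-valued and holomorphic in $(s,u)$, with at most a pole along $u=0$. Boundedness excludes the pole.

Shrinking $I$ again, we have $\delta=u^k\delta_1(s,u)$ with $k\ge1$ and $\delta_1(s,0)\ne0$. By (4.1), the pullback of $\alpha\,d\delta+\delta\,\beta\cdot dz$ to $\{u>0\}$ is exact. Its exterior derivative therefore vanishes:
$$\omega\wedge d\delta+\delta\sum_i d\beta_i\wedge dz_i=0.$$
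Multiply by $u/\delta$, evaluate on $(\partial_s,\partial_u)$, and let $u\to0$. This gives $k\,\omega(\gamma')=0$, a contradiction.

Now let $\Sigma$ be a cell, and put $G(t,z,\alpha,\beta)=a(t,z)-\alpha$ on its open domain in $\mathbb R\times\Sigma$. The set $Z=\{G=0,\ \partial_tG\ne0\}$ is a smooth manifold. Since $\omega$ vanishes on $\Sigma$, the differential of $G$ along $\Sigma$ is $(\nabla_za-\beta)\cdot dz$. A solution of (4.2) is thus a critical point of the function $t:Z\to\mathbb R$. Sard's theorem finishes the proof. ∎

## 5. Distance in normal coordinates

From now on $M$ is closed. We write $A[m]=A(m,m)$ for a symmetric bilinear form $A$.

**Lemma 5.1.** *Every metric in $\mathcal M^3$ has a neighbourhood $U$ for which there is $\rho>0$ with the following properties. For $g\in U$, the injectivity radius exceeds $8\rho$, balls of radius at most $4\rho$ are convex, and geodesic segments in these balls are minimizing. Moreover, in the normal coordinates given by any orthonormal frame:*

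1. *If $g$ is smooth, there is a smooth family $A(x,y)$ of quadratic forms on $\Lambda^2\mathbb R^n$, with $\|A\|\le1/(8\rho^2)$, such that*
$$d_g(x,y)^2=|x-y|^2+A(x,y)[x\wedge y]\qquad(x,y\in B_{2\rho}).$$
*The forms $A$ vary smoothly in smooth families of metrics. The geodesic $c:[0,1]\to B_{2\rho}$ from $x$ to $y$ satisfies $|c\wedge\dot c|\ge\frac12|x\wedge y|$.*
2. *Suppose $g_j\to g$ in $\mathcal M^3$ with $g$ smooth, the frames converge, and $x_j,y_j\in\bar B_\rho$. Then there are $A_j\to A$ in $C^1_{\rm loc}$ such that $|x-y|^2+A_j(x,y)[x\wedge y]$ has the same value and differential at $(x_j,y_j)$ as $d_{g_j}(x,y)^2$, written in $g_j$-normal coordinates.*

*Proof.* The assertions about balls are standard. We next derive the classical Riemann–Cartan form of the metric, keeping track of regularity.

Let $\mathsf K(x)$ be the curvature operator in the radially parallel frame. It is $C^1$ in $x$. Fix $x$, and put $Ww=x\wedge w$. Then $g_x(v,v)=|J(1)|^2$, where
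$$J''=-W^*\mathsf K(sx)WJ,\qquad J(0)=0,\quad J'(0)=v.$$
The bivector $\mu=WJ$ solves $\mu''=-WW^*\mathsf K(sx)\mu$ with $\mu(0)=0$ and $\mu'(0)=x\wedge v$. So it depends linearly on $x\wedge v$. Integrating twice gives $J(1)=v-W^*T(x)(x\wedge v)$, with $T$ of class $C^1$. Hence
$$g_x(v,v)=|v|^2+R(x)[x\wedge v], \tag{5.1}$$
where $R[m]=-2\langle m,Tm\rangle+|W^*Tm|^2$. On a fixed small ball, $R\in C^1$ depends continuously on $g\in\mathcal M^3$ and on the frame. In particular it is uniformly bounded in $C^1$ if $U$ is small.

Let $c$ be the geodesic from $x$ to $y$, and put $m=c\wedge\dot c$. The Euler–Lagrange equation of (5.1) is
$$g_c(\ddot c,w)=-(\partial_{\dot c}R)(m,c\wedge w)-2R(m,\dot c\wedge w)+\tfrac12(\partial_wR)(m,c\wedge\dot c). \tag{5.2}$$
Read the right side as linear in the first argument $m$. This gives $\ddot c=B(s)m$ with $\|B\|\le C\rho$. Since $\dot m=c\wedge Bm$, we have $m(s)=Z(s)m(0)$ for a fundamental matrix $Z=I+O(\rho^2)$. Also
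$$x\wedge y=m(0)+x\wedge\int_0^1(1-s)B(s)Z(s)m(0)\,ds=(I+O(\rho^2))\,m(0).$$
Invert this operator. For small $\rho$ we obtain $|m(s)|\ge\frac12|x\wedge y|$. Integrating $\ddot c=Bm$ twice then gives
$$c(s)=c_0(s)+N(s;x,y)(x\wedge y),\qquad c_0(s)=(1-s)x+sy. \tag{5.3}$$
Here $N$ is an operator that vanishes at $s=0,1$, and $N,\dot N=O(\rho)$. By construction $N$ and $\dot N$ depend continuously on $s,x,y$, the frame and $g\in\mathcal M^3$. They are smooth for smooth families of metrics.

Now take *any* family $N$ that vanishes at $s=0,1$, and define a path $c$ by (5.3). Then $c\wedge\dot c=P(x\wedge y)$, where $P\mu=\mu+c_0\wedge\dot N\mu+N\mu\wedge\dot c$. So $\int_0^1g(\dot c,\dot c)\,ds$ equals $|x-y|^2+A_{R,N}(x,y)[x\wedge y]$, where
$$A_{R,N}[\mu]=\int_0^1\big(|\dot N\mu|^2+R(c)[P\mu]\big)\,ds.$$
Taking the family $N=N_g$ that gives the geodesics proves (1), after decreasing $\rho$.

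For (2), put
$$N^j(s;x,y)=N_g(s;x,y)+N_{g_j}(s;x_j,y_j)-N_g(s;x_j,y_j)$$
and $A_j=A_{R_{g_j},N^j}$. The added term does not depend on $(x,y)$ and tends to zero in $C^1([0,1])$. Also $R_{g_j}\to R_g$ in $C^1$. So $A_j\to A$ in $C^1_{\rm loc}$.

The function $|x-y|^2+A_j[x\wedge y]$ is the $g_j$-energy of a path from $x$ to $y$. It is therefore at least $d_{g_j}^2$, with equality at the interior point $(x_j,y_j)$. The differentials agree there. ∎

## 6. Generic isolation

Choose the branches of Section 2 so that Lemma 5.1 holds on each domain. Fix a branch $(U,V(\cdot))$ and its $\rho$.

A **marking** of $g\in U$ is a finite subset $P$ of $V(g)$ containing all vertices, together with a number $r>0$, such that:

* the components of $V(g)\setminus P$, called **links**, are arcs of length less than $\rho$;
* the balls $\bar B(p,3r)$, $p\in P$, are disjoint, and each meets only the links that end at its centre.

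Every finite subset of $V(g)$ is contained in the set $P$ of some marking. Note that $6r<\rho$.

Let $K\subset M$ be compact. Call $g\in U$ **$K$-bad** if there are $g_j\to g$ in $\mathcal M^3$ and $g_j$-nets $V_j\ne V(g_j)$ that converge to $V(g)$ and have all their vertices in $K$. By a diagonal argument, the $K$-bad metrics form a closed subset of $U$.

**Proposition 6.1.** *Let $g\in U$ be smooth, with a marking $(P,r)$ such that $K\subset\bigcup_{p\in P}B(p,r)$. Then $g$ is a $C^\infty$-limit of smooth metrics that are not $K$-bad.*

*Proof.* Write $V=V(g)$, and let $w_e$ be the weight of the link $e$.

**Step 1: the semialgebraic models.** Consider families $\lambda=(v_{p,e})$ of unit vectors in $\mathbb R^n$, indexed by the links $e$ and their endpoints $p$. Let $\mathcal B$ be the compact algebraic set of families with $\sum_ew_ev_{p,e}=0$ for each $p$. After we choose orthonormal frames at the points of $P$, the outgoing directions of $V$ define a point of $\mathcal B$.

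A *type* is a finite graph with positive integer weights $w_E$ and the following labels. Each node is assigned to a point $p\in P$. Some nodes, called *ports*, are also assigned to a link $e$ ending at $p$. Each edge $E$ is of one of two kinds:

* a *chord*, which joins distinct nodes assigned to the same $p$;
* a *bridge*, which joins ports labelled $(p,e)$ and $(p',e)$, where $p,p'$ are the two ends of $e$.

There are countably many types.

Given a type, let $Y$ be the Nash manifold of configurations $q$ that place each port on the sphere $\partial B_r\subset\mathbb R^n$ and every other node in $B_r$, with the two ends of each chord distinct. For a chord with ends $x,y$, put
$$\psi_E=\frac{x\wedge y}{|x-y|^{1/2}},\qquad b_E=\frac{x\wedge y}{|x-y|}.$$
Note that $|b_E|\le r$. For a bridge along $e$ with ends $x,x'$, put
$$\psi_E=(x-rv_{p,e},\ x'-rv_{p',e})\in\mathbb R^{2n}.$$
Define
$$f=\sum_{\rm chords}w_E|x-y|,\qquad\delta=\sum_E|\psi_E|^2.$$
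On $X=\{\delta>0\}\subset\mathcal B\times Y$ define
$$\nu_E=\psi_E/\sqrt\delta,\qquad z=\big(q,(b_E),(\nu_E)\big).$$
These data are as in Section 4, and $z$ is bounded. Call $\lambda$ *good* if it satisfies Lemma 4.1(1) for every type. By Baire's theorem, good points are dense in $\mathcal B$.

**Step 2: we may assume that the directions of $V$ are good.** Let $\lambda'\in\mathcal B$ be good and close to the directions of $V$. Replace the end pieces of each link, of length slightly more than $3r$, by the geodesics with initial directions $\lambda'$. Interpolate smoothly in between. This gives an embedded graph $V'$, balanced at $P$ and $C^\infty$-close to $V$.

The curvature vector $\kappa$ of the links of $V'$ is $C^\infty$-small, and is supported at a fixed positive distance from the balls $\bar B(p,3r)$. Using disjoint tubular neighbourhoods, choose a $C^\infty$-small function $u$ that vanishes on $V'$ and near these balls, with $\nabla u=\kappa$ along $V'$.

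In the metric $g'=\exp(2u)\,g$, the curvature vector is $\exp(-2u)(\kappa-\nabla^\perp u)=0$. So $V'$ is a $g'$-net, and $V'=V(g')$ by (B2). The balls are unchanged, and $(P,r)$ is a marking of $g'$. Since $g'$ can be arbitrarily $C^\infty$-close to $g$, we may replace $g$ by $g'$. Let $\lambda$ denote its good family of directions.

**Step 3: a positive perturbation.** Define a nonnegative smooth tensor
$$h=\sum_{p}\chi_p\,|x\wedge dx|^2+\sum_e\chi_e\,\mathrm{dist}_g(\cdot,e)^2\,g.$$
In the $p$-th term, $x$ denotes normal coordinates at $p$, and $\chi_p\geq0$ is supported in $B(p,3r)$ and equals $1$ on $B(p,2r)$. The function $\chi_e\ge0$ is positive at the midpoint of $e$. Its support is a small neighbourhood of that point, disjoint from the balls and from the other links.

Put $g_t=g+th$ for small $|t|$. In $B(p,3r)$ this metric has the form (5.1). By (5.2), radial lines are still unit speed geodesics. So the normal coordinates on this ball do not depend on $t$. The second sum vanishes to second order along $V$. Thus $V$ is a $g_t$-net, and $V(g_t)=V$ by (B2). The marking and the directions $\lambda$ do not depend on $t$.

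Let $A^t_p$ be the form of Lemma 5.1 for $g_t$ at $p$. For $x,y\in B_{2\rho}$ and $|b|<2\rho$, put
$$\Phi_A(x,y,b,\nu)=\frac{A(x,y)[\nu]}{1+\sqrt{1+A(x,y)[b]}}.$$
For each chord we have the identity
$$\sqrt{|x-y|^2+A(x,y)[x\wedge y]}=|x-y|+\delta\,\Phi_A(x,y,b_E,\nu_E). \tag{6.1}$$

For a link $e$ from $p$ to $p'$, consider the function
$$D^t_e(x,x')=d_{g_t}(\exp_px,\exp_{p'}x')$$
on $\partial B_r\times\partial B_r$. It is smooth near $(rv_{p,e},rv_{p',e})$. This point is critical, because $e$ meets both spheres orthogonally. Let $Q_e^t$ be the Hessian there, extended to $\mathbb R^{2n}$ by orthogonal projection onto the tangent space $T_e$ at that point. For each type define the smooth function
$$a(t,z)=\sum_{\rm chords}w_E\,\Phi_{A_p^t}(x,y,b_E,\nu_E)+\frac12\sum_{\rm bridges}w_E\,Q_e^t[\nu_E].$$

**Claim.** *If $g_t$ is $K$-bad, then (4.2) has a solution $z$ for some type.*

By Lemma 4.1(2), the claim implies that $g_t$ is not $K$-bad for almost every small $t$. This proves the proposition. To prove the claim, fix $t$, and let $g_j\to g_t$ and $V_j\to V$ be as in the definition of $K$-bad.

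**Step 4: the configuration of $V_j$.** Choose marked points on $V(g_j)$ that converge to those of $V$, with vertices corresponding to vertices. Choose converging $g_j$-orthonormal frames at these points. The directions of $V(g_j)$ give points $\lambda_j\to\lambda$ in $\mathcal B$. We use $g_j$-normal coordinates at the marked points.

For some $\eta>0$ and all large $j$, the vertices of $V_j$ lie within distance $r-\eta$ of the marked points. Outside these smaller balls, $V_j$ consists of disjoint geodesic arcs of constant weight. By Hausdorff convergence, those arcs that reach the spheres of radius $r$, or lie outside them, are $C^1$-close to links. Each such arc therefore runs along a link from one ball to the other, and crosses each of the two spheres once, transversally.

Cut $V_j$ at these spheres. The crossing points are ports, and the outer arcs are bridges. The pieces inside the balls are chords. All these segments are minimizing. By Corollary 3.4 only finitely many types occur, so we may assume that the type is constant. Let $q_j\in Y$ be the configuration of $V_j$. By the first variation formula, $q_j$ is a critical point of
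$$F_j(q)=\sum_Ew_E\,d_{g_j}(\text{ends of }E).$$

Put $\delta_j=\delta(\lambda_j,q_j)$. We check that $\delta_j\to0$. For bridges, $\psi_E\to0$ by Hausdorff convergence. For chords, $|\psi_E|^2\le r^2|x-y|$, which handles those whose length tends to zero. A limit chord of positive length lies in $V$. It therefore lies on a line through the origin, and $x\wedge y\to0$.

We also have $\delta_j>0$ for large $j$. Suppose $\delta_j=0$. Then every bridge is the middle part of a link of $V(g_j)$. By convergence of mass and integrality, each link carries one bridge, of weight $w_e$. Every chord lies on a line through the origin of its ball, so there is no vertex away from the origin. Inside each ball, $V_j$ therefore consists of the radii to the ports, with the weights of the corresponding bridges. Thus $V_j=V(g_j)$, which was excluded.

Pass to a subsequence so that $z_j=z(\lambda_j,q_j)$ converges to some $z_\infty$. This limit lies in the domain of $a(t,\cdot)$.

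**Step 5: the limiting equation.** For each chord, Lemma 5.1(2) and (6.1) show that at $q_j$ the differential of its $g_j$-length equals that of
$$|x-y|+\delta\,\Phi_{A_j}(x,y,b_E,\nu_E),$$
where $\Phi_{A_j}\to\Phi_{A_p^t}$ in $C^1_{\rm loc}$.

Now consider a bridge along $e$. Since $g_j\to g_t$ in $C^3$, the exponential maps converge in $C^2$. So the $g_j$-length of the bridge, as a function of its ends, converges to $D_e^t$ in $C^2$ near the critical point. It has a critical point where $\psi_E=0$. Hence its differential at $q_j$ is
$$d\big(\tfrac12Q_e^t[\psi_E]\big)+\zeta_j\cdot d\psi_E,\qquad|\zeta_j|=o(\sqrt{\delta_j}).$$
Here we used that $d\psi_E$ is the inclusion of the tangent space of $\partial B_r\times\partial B_r$ into $\mathbb R^{2n}$. Since $\psi_E=\sqrt\delta\,\nu_E$, we have $Q^t_e[\psi_E]=\delta\,Q^t_e[\nu_E]$ and
$$\zeta_j\cdot d\psi_E=\frac{\zeta_j\cdot\nu_E}{2\sqrt{\delta_j}}\,d\delta+\delta_j\,\frac{\zeta_j}{\sqrt{\delta_j}}\cdot d\nu_E.$$

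Sum over all edges. At $q_j$ we obtain
$$0=dF_j=df+\alpha_j\,d\delta+\delta_j\,\beta_j\cdot dz,$$
with $\alpha_j\to a(t,z_\infty)$ and $\beta_j\to\nabla_za(t,z_\infty)$. Thus $(z_j,\alpha_j,\beta_j,\delta_j)\in S_{\lambda_j}$. Since $\lambda$ is good,
$$\big(z_\infty,a(t,z_\infty),\nabla_za(t,z_\infty)\big)\in\Lambda_\lambda.$$

**Step 6: $\partial_ta(t,z_\infty)>0$.** Let $x,y\in\bar B_r$ be the coordinates of the ends of a chord of $q_j$. Let $c:[0,1]\to\bar B_r$ be the $g_t$-geodesic between the points with these $g_t$-normal coordinates. By (6.1), the first variation of distance with respect to the metric, and Lemma 5.1(1),
$$\delta_j\,\partial_t\Phi_{A_p^t}=\partial_td_{g_t}(x,y)=\frac{1}{2d_{g_t}(x,y)}\int_0^1|c\wedge\dot c|^2\,ds\ge\frac{|x\wedge y|^2}{16|x-y|}.$$
So $\partial_t\Phi_{A_p^t}\ge|\nu_E|^2/16$ at $z_j$, and by continuity also at $z_\infty$.

For a bridge, the component of $\psi_E$ normal to $T_e$ is $o(|\psi_E|)$. So $\nu_E\in T_e$ at $z_\infty$. We show that $\partial_tQ^t_e$ is positive definite on $T_e$. If $c$ is the $g_t$-geodesic realizing $D_e^t$, then
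$$\partial_tD_e^t=\frac1{2D_e^t}\int_0^1h(\dot c,\dot c)\,ds\ \ge\ \frac1{2D_e^t}\int_0^1\chi_e(c)\,\mathrm{dist}_g(c,e)^2\,g(\dot c,\dot c)\,ds.$$
Both sides are nonnegative and vanish at the critical point, so their Hessians there satisfy the same inequality.

In a direction $\nu\in T_e\setminus\{0\}$, the Hessian of the right side is a positive multiple of $\int\chi_e|J|^2$. Here $J$ is the normal $g_t$-Jacobi field with boundary values $\nu$. A nonzero Jacobi field has isolated zeros, so this integral is positive.

Since $\sum_E|\nu_E|^2=1$, we conclude that $\partial_ta(t,z_\infty)>0$. This proves the claim. ∎

## 7. Proof of Theorem A

Let $\mathcal K$ be the countable family of finite unions of closures of members of a countable base of $M$. For each branch $(U,V(\cdot))$ and each $K\in\mathcal K$, the smooth $K$-bad metrics form a closed subset of $U\cap\mathcal M^\infty$. Its boundary in $U\cap\mathcal M^\infty$ is nowhere dense in $\mathcal M^\infty$. Let $\mathcal G$ be the set of smooth bumpy metrics that lie in none of these boundaries. It is residual in $\mathcal M^\infty$, hence dense.

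Let $g\in\mathcal G$ and let $V$ be a $g$-net. By (B1), $V=V(g)$ for some branch. We claim:

**(I)** *If $g_j\to g$ in $\mathcal M^3$ and $g_j$-nets $V_j$ converge to $V$, then $V_j=V(g_j)$ for large $j$.*

Suppose $V_j\ne V(g_j)$ along a subsequence. By Corollary 3.4 we may assume that the vertices of $V_j$ converge to a finite subset $Z$ of $V$. Choose a marking $(P,r)$ with $Z\subset P$. Then choose $K\in\mathcal K$ with
$$Z\subset\operatorname{int}K\subset K\subset\bigcup_{p\in P}B(p,r).$$
The metric $g$ is $K$-bad. By Proposition 6.1 it lies in the boundary of the set of smooth $K$-bad metrics. This contradicts $g\in\mathcal G$ and proves (I).

By Corollary 3.4, the set of $g$-nets of length at most $L$ is compact. By (I) with $g_j=g$, it is discrete. So it is a finite set $\{V^1,\dots,V^N\}$. Choose a branch $V^i(\cdot)$ through each element.

Corollary 3.4 and (I) also give a $C^3$-neighbourhood $U'$ of $g$ such that, for $g'\in U'$, every $g'$-net of length at most $L$ is one of the $V^i(g')$. Shrink $U'$ so that these $N$ nets stay distinct.

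For constants $c$ near $1$ we have $cg\in U'$ and $V^i(cg)=V^i$. For all but finitely many such $c$, no $V^i$ has $cg$-length exactly $L$. For $g'$ near such a metric $cg$, the nets of length at most $L$ are then exactly the $V^i(g')$ with $i$ in a fixed set of indices.

Let $\mathcal O_L$ be the set of metrics with a $C^3$-neighbourhood on which the nets of length at most $L$ are given exactly by finitely many branches with distinct values. This set is open and has properties (1) and (2) of Theorem A. We have shown that every $g\in\mathcal G$ is a $C^\infty$-limit of smooth metrics in $\mathcal O_L$. Since $\mathcal G$ is dense in every $\mathcal M^k$, the theorem follows. ∎

**Remark (non-embedded parametrizations).** One might try to exclude the figure eights of [St, Remark 0.4] by proving generic nondegeneracy of all non-embedded $\Gamma$-nets. That statement is false.

On a closed surface, take a two-sided simple closed geodesic of length $2\pi$ along which the curvature is $\frac14+\epsilon\cos s$, with $\epsilon>0$ small. The Jacobi equation lies in the first instability zone of Mathieu's equation, so its monodromy has distinct negative eigenvalues. The geodesic and this property persist on an open set of metrics.

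For each such metric there is a nonzero normal Jacobi field with $J(s+\ell)=\mu J(s)$, where $\ell$ is the length and $\mu<0$. It changes sign, so $J(s_0)=J(s_0+\ell)=0$ for some $s_0$. Map both loops of a figure eight once around the geodesic, with the vertex at $s_0$. The field equal to $J$ on one loop and $-J$ on the other satisfies the vertex condition. It is therefore a non-tangential Jacobi field of this stationary $\Gamma$-net. Theorem A shows that generically such fields do not come from nearby stationary nets.
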